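\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\g{{\mathfrak g}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}
 {\begin{trivlist}\item[\hskip\labelsep{\bf Proof.}]}
 {\hfill$\Box$\end{trivlist}}

\begin{document}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\title{Topological strata of hypersurfaces and applications to equisingularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A theorem of A'Campo and L\^e says that a complex hypersurface with the embedded topological type of a hyperplane is non-singular. Fern\'andez de Bobadilla has conjectured a similar rigidity for one-dimensional critical loci. We settle the corresponding question for arbitrary strata of the partition of a hypersurface by local topological type: an analytic germ occurs as such a stratum if and only if it is a topological manifold. In particular, strata can be singular, and we give a polynomial in $14$ variables that is topologically trivial along a cuspidal stratum. As an application we show that a hypersurface need not have a coarsest topologically trivial stratification by complex manifolds.
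\end{abstract}

\section{Introduction}
One aim of equisingularity theory, set out in Zariski's questions \cite{zariski}, is to divide a hypersurface into complex manifolds along each of which the singularity does not change. For Whitney equisingularity there is a canonical way to do this, since Teissier \cite{teissier} proved that a coarsest Whitney stratification exists. For topological equisingularity there is an obvious candidate. We group together the points at which the hypersurface has the same embedded topological type, and call the connected components of the resulting sets the {\em topological strata}.

The basic question about these strata is whether they are non-singular. For sets of higher codimension they need not be, because a cuspidal curve in $\C^3$ is unknotted. Hypersurfaces are more rigid, as their complements carry monodromy. By A'Campo \cite{acampo} and L\^e \cite{le}, a hypersurface germ with the topological type of a hyperplane is non-singular, so the answer is positive for the open strata. (Higher multiplicities, by contrast, are not topological invariants, according to the recent preprint \cite{openai}.)

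The next case is that of a stratum which is the entire critical locus. Fern\'andez de Bobadilla conjectured that a germ topologically equivalent to the total space of a one-parameter $\mu$-constant family has non-singular critical locus, see Conjecture B of \cite{bob1dim}. This is closely tied to L\^e's conjecture on surfaces in $\C^3$ whose link is a sphere \cite{boble}. Criteria for smoothness of the critical locus, and special cases of the conjecture, are given in \cite{lemassey,masseybeta,heplermassey}, and the surrounding problems are surveyed in \cite{bobsurvey}. The closest result in the other direction is an example in \cite{bob1dim} of a topologically trivial family whose critical curve is singular in the special member only. That example does not assert that the topological type is constant along the curve through its singular point. To our knowledge no singular topological stratum of a hypersurface was known.

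The purpose of this paper is to determine exactly which germs are topological strata. A stratum is easily seen to be a topological manifold, and Theorem \ref{main} says that this is the only restriction. Every irreducible curve germ occurs, as do Brieskorn's normal singularities with spherical link. Our strata lie inside larger critical loci, so we do not decide Conjecture B itself. We show that it has no extension to all strata.

The examples come from one cubic, $v^Tuw$, where $u$ is a matrix with two rows. The equations of the desired stratum are substituted into some entries of $u$. Substitution into a matrix of coefficients is also the source of the counterexamples in \cite{bobanswers}, where the matrix is symmetric. The special feature of our cubic is that, given one spare entry, the topological type of the result depends only on the embedded topology of the zero set of the equations.

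Section \ref{sec:defs} contains the definitions and some elementary topology. In Section \ref{sec:fields} we introduce the cubic and construct homeomorphisms by integrating vector fields. In Section \ref{sec:compl} we compute local complements, which separate the intended stratum from all other points. The main theorem is proved in Section \ref{sec:main}.

Section \ref{sec:appl} gives an explicit example, a deformation that smooths a stratum, and a proof that Teissier's theorem has no analogue for topologically trivial stratifications. The last section indicates what remains open.

\section{Topological strata and basic definitions}
\label{sec:defs}
Throughout, $X$ is a hypersurface in a complex manifold $M$. The zero set of a map $f$ is written $V(f)$, and $|\cdot|$ is the Hermitian norm. Cohomology has rational coefficients.

\begin{definition}
Two points $q,q'\in X$ have the same {\em topological type} if there is a homeomorphism of germs $(M,X,q)\to(M,X,q')$. A {\em topological stratum} of $X$ is a connected component of the set of points of a given topological type.
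\end{definition}

\begin{proposition}
\label{necessary}
A topological stratum is a locally closed analytic subset of $M$ and is a topological manifold.
\end{proposition}
\begin{proof}
Let $Y$ be the set of points of a given type, and choose a complex analytic Whitney stratification of $X$ with connected strata. By the Thom--Mather theorem \cite{mather} the type is constant on each Whitney stratum, so $Y$ is a union of them. Let $Y_0$ be one of largest dimension in $Y$, and take $q_0\in Y_0$. Local finiteness and the frontier condition give $Y=Y_0$ near $q_0$.

For any $q\in Y$ there is a homeomorphism $(M,X,q_0)\to(M,X,q)$, and it preserves $Y$. So near $q$ the set $Y$ is closed and is a topological manifold. Being closed, it is there the union of the closures of finitely many Whitney strata, and hence is analytic.
\end{proof}

The strata we construct will have a stronger property than constancy of type.

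\begin{definition}
A subset $Y$ of a complex manifold is {\em locally flat} if each point of $Y$ has an open neighbourhood $W$ with a topological open embedding
\[
(\nu,t):W\to\C^a\times\C^s\quad\mbox{such that}\quad Y\cap W=\nu^{-1}(0).
\]
A function $f$ is {\em topologically trivial along $Y$} if these embeddings can be chosen so that $f$ depends only on $\nu$.
\end{definition}
If $f$ is topologically trivial along $Y\subseteq V(f)$, then translation in $t$ shows that the topological type of $V(f)$ is locally constant on $Y$.

Local flatness can be achieved by adding variables. The argument is Klee's \cite{klee}.

\begin{lemma}
\label{klee}
Suppose that $S$ is a closed subset of an open set $U\subseteq\C^m$ and that $\varphi:S\to\C^s$ is a homeomorphism. Then there is an open embedding
\[
\psi=(\nu,t):U\times\C^s\to\C^m\times\C^s
\]
with $\nu^{-1}(0)=S\times\{0\}$ and $t(z,0)=\varphi(z)$ for $z\in S$. If $U=\C^m$, then $\psi$ is onto.
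\end{lemma}
\begin{proof}
By Tietze's theorem $\varphi$ extends to a continuous map $\Phi:U\to\C^s$. Put
\[
t(z,\zeta)=\zeta+\Phi(z),\qquad \nu(z,\zeta)=z-\varphi^{-1}(t(z,\zeta)).
\]
Then $\psi$ is a shear of $U\times\C^s$ followed by a shear of $\C^m\times\C^s$, and both shears are homeomorphisms. The equation $\nu=0$ says that $z\in S$ and $\varphi(z)=\zeta+\Phi(z)$, that is, $z\in S$ and $\zeta=0$.
\end{proof}

\begin{example}
\label{cusp}
The curve $z_1^2=z_2^3$ is homeomorphic to $\C$ by $(s^3,s^2)\mapsto s$. By the lemma, a homeomorphism of $\C^3$ carries the cusp
\[
S=\{z_1^2-z_2^3=z_3=0\}
\]
to the line $z_1=z_2=0$.

The obvious hypersurface singular along $S$ does not inherit this flatness. The Milnor fibre of $(z_1^2-z_2^3)^2+z_3^2$ has the homotopy type of a circle at a general point of $S$, while at the origin its second Betti number is $4$.
\end{example}

To distinguish topological types we use complements. Call a decreasing fundamental system of neighbourhoods $(N_i)$ of $q\in X$ {\em good} if all the inclusions $N_{i+1}\setminus X\to N_i\setminus X$ are homotopy equivalences. Small balls form a good system by the conic structure theorem \cite{bv}.

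\begin{lemma}
\label{good}
Suppose that $(N_i)$ and $(N'_j)$ are good systems at $q$ and that $N'_j\subseteq N_i$. Then $N'_j\setminus X\to N_i\setminus X$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
Choose $N'_k\subseteq N_l\subseteq N'_j\subseteq N_i$ with $k\geq j$ and $l\geq i$, and let $\alpha,\beta,\gamma$ be the three successive inclusions of complements. Since $\beta\alpha$ and $\gamma\beta$ are homotopy equivalences, so is $\beta$, and therefore so is $\gamma$.
\end{proof}

We call this common homotopy type the {\em local complement} of $X$ at $q$. Homeomorphisms preserve good systems, so it depends only on the topological type.

\section{Equivalence via vector fields}
\label{sec:fields}
Fix $r\geq1$ and let $E=\C^2\times\C^{r+1}\times\C^{r+2}$. Write its points as $x=(v,w,y)$, where
\[
v=(v_0,v_1),\qquad w=(w_0,\dots,w_r),\qquad y=(y_0,\dots,y_{r+1}).
\]
Let $c(v,w)\in\C^{r+2}$ be the vector of coefficients of the polynomial
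\[
(v_0+v_1T)(w_0+w_1T+\dots+w_rT^r).
\]
Thus $c_a=v_0w_a+v_1w_{a-1}$, with the convention $w_{-1}=w_{r+1}=0$.

\begin{definition}
The {\em model cubic} $F:E\times\C^r\to\C$ is
\[
F(x,p)=\sum_{a=0}^{r+1}y_a\,c_a(v,w)+v_0\sum_{j=1}^r p_jw_j .
\]
For a continuous map $g:Z\to\C^r$ from a topological space $Z$ we define
\[
f_g:E\times Z\to\C,\qquad f_g(x,z)=F(x,g(z)).
\]
\end{definition}

Regarding $v$ and $w$ as columns, we have $F=v^Tuw$, where
\[
u=\begin{pmatrix}
y_0&y_1+p_1&\cdots&y_r+p_r\\
y_1&y_2&\cdots&y_{r+1}
\end{pmatrix}.
\]
We number the rows and columns from $0$. The map $(y,p)\mapsto u$ is a linear isomorphism onto the space of all $2\times(r+1)$ matrices, and $p_j=u_{0j}-u_{1,j-1}$. We can therefore use $(v,w,u)$ as coordinates on $E\times\C^r$.

Let $\g$ be the vector space of linear endomorphisms $A$ of $E\times\C^r$ with $dF_q(Aq)=0$ for all $q$. These are the linear vector fields that annihilate $F$. Let $\pi:E\times\C^r\to\C^r$ be the projection.

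\begin{lemma}
\label{span}
For every $q\neq0$ we have $\pi(\g q)=\C^r$.
\end{lemma}
\begin{proof}
Suppose that a non-zero form $\sum\xi_jp_j$ vanishes on $\g q$, where $q=(v,w,u)$. We show that $q=0$. The form equals $\sum\Xi_{ij}u_{ij}$, where
\[
\Xi=\begin{pmatrix}
0&\xi_1&\cdots&\xi_{r-1}&\xi_r\\
-\xi_1&-\xi_2&\cdots&-\xi_r&0
\end{pmatrix}.
\]
If $j$ is the first index with $\xi_j\neq0$, then columns $j-1$ and $j$ have determinant $\xi_j^2$. Hence $\Xi$ has rank $2$. We test the form on three kinds of element of $\g$; components not mentioned are zero.

First take $\dot u=(v_1,-v_0)^Tb^T$ with $b\in\C^{r+1}$. This annihilates $F$ because $v^T\dot u=0$. We obtain $(v_1,-v_0)\,\Xi\,b=0$ for all $b$. The rows of $\Xi$ are independent, so $v=0$.

Next take $\dot u=a(Kw)^T$ with $a\in\C^2$ and $K$ skew-symmetric. This annihilates $F$ because $\dot uw=0$. We obtain $\Xi Kw=0$ for all such $K$. If $w\neq0$, choose $e$ with $e^Tw=1$. Every $b$ with $b^Tw=0$ equals $Kw$ for $K=be^T-eb^T$. Then $\Xi$ vanishes on a hyperplane, contradicting its rank. So $w=0$.

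Finally take $\dot u=u\beta$ and $\dot w=-\beta w$, with $\beta$ any square matrix of size $r+1$. We obtain ${\rm tr}(\Xi^Tu\beta)=0$ for all $\beta$, so $\Xi^Tu=0$. As $\Xi^T$ is injective, $u=0$.
\end{proof}

We now lift and integrate vector fields, as in the proofs of the isotopy lemmas \cite{mather}. Here the lifts are smooth and bounded away from the origin, so no stratification theory is needed.

\begin{proposition}
\label{transport}
Suppose that $g,g':Z\to\C^r$ are continuous maps such that
\begin{enumerate}
\item $g$ and $g'$ have the same zero set $S$, and
\item for $z\notin S$ the segment from $g(z)$ to $g'(z)$ does not contain $0$.
\end{enumerate}
Then there is a homeomorphism $H(x,z)=(H_z(x),z)$ of $E\times Z$, equal to the identity on $E\times S$, with $f_{g'}\circ H=f_g$. Furthermore, for each $(x,z)$ some linear automorphism preserving $F$ carries $(x,g(z))$ to $(H_z(x),g'(z))$.
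\end{proposition}
\begin{proof}
By Lemma \ref{span}, near each point of the unit sphere of $E\times\C^r$ there are $A_1,\dots,A_r\in\g$ for which the vectors $\pi(A_jq)$ form a basis of $\C^r$. Expanding $e\in\C^r$ in these bases and using a partition of unity, we obtain elements $A(q,e)\in\g$, smooth in $q$ and linear in $e$, such that
\[
\pi(A(q,e)q)=e .
\]
Extend to all $q\neq0$ by $A(\lambda q,e)=\lambda^{-1}A(q,e)$ for $\lambda>0$. The displayed identity still holds. By compactness of the sphere there is a constant $C$ with $|A(q,e)q|\leq C|e|$ for all $q\neq0$.

Suppose that the segment from $p$ to $p'$ misses $0$, and consider the equation
\[
\dot q=A(q,p'-p)\,q,\qquad q(0)=(x,p).
\]
A solution satisfies $\pi(q(\tau))=p+\tau(p'-p)$ and has speed at most $C|p'-p|$. For $0\leq\tau\leq1$ it therefore stays in a compact set not containing the origin, and so it exists on this whole interval. Write $q(1)=(T_{p,p'}(x),p')$. Then $T_{p,p'}(x)$ is continuous in $(x,p,p')$ and
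\begin{equation}
\label{estimate}
F(T_{p,p'}(x),p')=F(x,p),\qquad |T_{p,p'}(x)-x|\leq C|p'-p| .
\end{equation}
Reversing time shows that $T_{p',p}$ is the inverse of $T_{p,p'}$. Also $q(\tau)=\gamma(\tau)q(0)$, where $\gamma$ solves the linear equation $\dot\gamma=A(q(\tau),p'-p)\gamma$ with $\gamma(0)={\rm id}$. The coefficient lies in $\g$, so every $\gamma(\tau)$ preserves $F$.

Put $H_z=T_{g(z),g'(z)}$ for $z\notin S$, and $H_z={\rm id}$ for $z\in S$. Then $H$ is continuous over the open set $Z\setminus S$. It is continuous at points over $S$ by the inequality in (\ref{estimate}). Exchanging $g$ and $g'$ gives a continuous inverse, and the remaining assertions have just been checked.
\end{proof}

Condition (ii) is automatic if $g$ and $g'$ take values in complementary subspaces. One unused coordinate is enough to exploit this.

\begin{theorem}
\label{invariance}
Suppose that $g:Z\to\C^r$ and $g':Z'\to\C^r$ are continuous and that their last components vanish identically. Let $\psi:Z\to Z'$ be a homeomorphism carrying $V(g)$ onto $V(g')$.

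Then there is a homeomorphism $\Psi:E\times Z\to E\times Z'$ covering $\psi$, equal to ${\rm id}\times\psi$ over $V(g)$, such that $f_{g'}\circ\Psi=f_g$.
\end{theorem}
\begin{proof}
Let $\rho=(0,\dots,0,|g|)$. Proposition \ref{transport} applies to the pair $g,\rho$ and to the pair $\rho,g'\circ\psi$. Compose the two resulting homeomorphisms, and then apply ${\rm id}\times\psi$.
\end{proof}

\section{Inequivalence via local complements}
\label{sec:compl}
In this section $Z$ is open in some $\C^m$ and $g:Z\to\C^r$ is holomorphic. We put
\[
S=V(g),\qquad X=V(f_g)\subset E\times Z,\qquad \widehat S=\{0\}\times S\subset X .
\]
Nothing is assumed about the singularities of $S$. We first describe $X$ away from $\widehat S$.

\begin{lemma}
\label{normalforms}
Suppose that $(x,z)\in X\setminus\widehat S$, and let $q=(x,g(z))$. Then there is a polynomial $h$ in the following list such that, in suitable local holomorphic coordinates, both $f_g$ at $(x,z)$ and $F$ at $q$ are equal to $h$:
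\begin{enumerate}
\item a coordinate function;
\item a non-degenerate quadratic form in $4$ or $2r+2$ of the coordinates;
\item $a_0b_0+d\,(a_1b_1+\dots+a_rb_r)$, in $2r+3$ of the coordinates.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $q=(v,w,u)\neq0$. We first write $F=h\circ\theta$, where $\theta$ is a germ of submersion vanishing at $q$. If $q$ is not critical, take $\theta=F$. Otherwise $vw^T=0$, $uw=0$ and $v^Tu=0$ at $q$, and there are three cases.

If $v\neq0$, then $w=0$. The map $\theta=(v^Tu,w)$ is a submersion and gives a quadratic form of rank $2r+2$.

If $v=0$, and either $w\neq0$ or $u$ has rank $2$, then $\theta=(v,uw)$ is a submersion and gives a quadratic form of rank $4$.

If $v=w=0$ and $u$ has rank $1$, then after permuting rows and columns we have $u_{00}\neq0$. Near $q$,
\[
F=\Bigl(v_0+\frac{u_{10}}{u_{00}}v_1\Bigr)\sum_{j=0}^ru_{0j}w_j
+v_1\sum_{j=1}^r\Bigl(u_{1j}-\frac{u_{10}u_{0j}}{u_{00}}\Bigr)w_j .
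\]
The $2r+3$ factors appearing here vanish at $q$ and have independent differentials there. This gives (iii).

It remains to pass from $F$ to $f_g$. In case (i) the germ $\theta^{-1}(0)$ is $V(F)$, in case (ii) it is the critical set, and in case (iii) it is the set of critical points where the Hessian has rank $2$. Each is preserved by the flows of elements of $\g$, so $\g q\subseteq\ker d\theta_q$. By Lemma \ref{span}, $\ker d\theta_q$ and $E\times\{0\}$ span $E\times\C^r$. Hence $d\theta_q$ is surjective on $E\times\{0\}$. It follows that $\theta\circ({\rm id}\times g)$ is a submersion at $(x,z)$, and its composite with $h$ is $f_g$.
\end{proof}

\begin{corollary}
\label{away}
The function $f_g$ is reduced and $X$ is normal. At a point of $X\setminus\widehat S$ the local complement has no cohomology in degrees above $2r+3$.
\end{corollary}
\begin{proof}
The critical sets of the polynomials in the list have codimension at least $4$, as does $\widehat S$. The first statement follows, by Serre's criterion.

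If $h$ involves $k$ coordinates, then the local complement is that of $V(h)\subset\C^k$. It is represented by a Stein manifold of dimension $k\leq2r+3$, which has no cohomology above degree $k$, see \cite{af}.
\end{proof}

Along $\widehat S$ the complement has cohomology in a higher degree. Since $f_g$ vanishes when $v=0$ or $w=0$, there is a map to a product of spheres,
\[
\sigma=\Bigl(\frac v{|v|},\frac w{|w|},\frac{f_g}{|f_g|}\Bigr):
(E\times Z)\setminus X\to {\mathbb S}^3\times{\mathbb S}^{2r+1}\times{\mathbb S}^1 .
\]

\begin{theorem}
\label{complement}
At every point of $\widehat S$ the map $\sigma$ is a homotopy equivalence on the local complement. Consequently, $\widehat S$ is precisely the set of points of $X$ at which the local complement has non-zero cohomology in degree $2r+5$.
\end{theorem}
\begin{proof}
A product of non-zero polynomials is non-zero. So by compactness and bilinearity there is $\kappa>0$ with
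\[
|c(v,w)|\geq\kappa\,|v|\,|w| .
\]
Let $z_0\in S$ and $\epsilon>0$. Choose an open ball $B\subseteq Z$ about $z_0$, of radius less than $\epsilon$, on which $|g|<\kappa\epsilon/2$. Put
\[
N=\{(v,w,y,z):\ |v|<\epsilon,\ |w|<\epsilon,\ |y|<\epsilon,\ z\in B\}.
\]
We show that $\sigma$ is a homotopy equivalence on $N\setminus X$.

Write $f_g=c\cdot y+b$, where $c\cdot y=\sum c_ay_a$ and $b=v_0\sum g_j(z)w_j$. For $v\neq0$ and $w\neq0$ set $y^*=-b\,\overline c/|c|^2$. Since $|b|\leq|g|\,|v|\,|w|$, we have
\[
f_g=c\cdot(y-y^*),\qquad |y^*|\leq|g|/\kappa<\epsilon/2 .
\]
Let $N'$ be the part of $N\setminus X$ where $|y-y^*|<\epsilon/2$. Consider the homotopy
\[
y\mapsto y^*+\lambda(y-y^*),\qquad 1\geq\lambda\geq 1/3 .
\]
It keeps $y$ in the ball of radius $\epsilon$ and multiplies $f_g$ by $\lambda$. Thus it preserves both $N\setminus X$ and $N'$, and it ends in $N'$. So the inclusion $N'\to N\setminus X$ is a homotopy equivalence.

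Orthogonal projection of $y-y^*$ onto the line $\C\overline c$ does not change $f_g$ and does not increase $|y-y^*|$. The straight-line homotopy to this projection is a deformation retraction of $N'$ onto the set
\[
y=y^*+\tau\,\overline c/|c|,\qquad
0<|v|<\epsilon,\quad 0<|w|<\epsilon,\quad 0<|\tau|<\epsilon/2,\quad z\in B .
\]
In the coordinates $(v,w,\tau,z)$ this is a product of three punctured balls and $B$, and on it $f_g=\tau|c|$. Hence $\sigma$ is a homotopy equivalence there, and so also on $N\setminus X$.

A decreasing sequence of such sets $N$ with $\epsilon\to0$ is therefore a good system at $(0,z_0)$. Lemma \ref{good} gives the first statement, and Corollary \ref{away} then gives the second.
\end{proof}

Before turning to topological types we note that constancy of the Milnor fibre imposes no condition at all.

\begin{corollary}
\label{milnor}
For any $g$, the Milnor fibre of $f_g$ at each point of $\widehat S$ is homotopy equivalent to ${\mathbb S}^3\times{\mathbb S}^{2r+1}$. At all other points of $X$ its Betti number in degree $2r+4$ is zero.
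\end{corollary}
\begin{proof}
By Milnor's fibration theorem \cite{milnor}, the Milnor fibre is the homotopy fibre of $f_g/|f_g|$ on the local complement. This is the last component of $\sigma$, which gives the first statement. Elsewhere, Lemma \ref{normalforms} shows that the Milnor fibre is homotopy equivalent to a Stein manifold of dimension at most $2r+2$.
\end{proof}

\section{Realizing the strata}
\label{sec:main}
We keep the notation of the previous section and combine the two calculations.

\begin{proposition}
\label{flat}
Suppose the following:
\begin{enumerate}
\item The last component of the holomorphic map $g:Z\to\C^r$ is identically zero.
\item The set $S=V(g)$ is non-empty, connected and locally flat in $Z$.
\end{enumerate}
Then $f_g$ is topologically trivial along $\widehat S$, and $\widehat S$ is a topological stratum of $X$.
\end{proposition}
\begin{proof}
Let $(\nu,t):W\to\C^a\times\C^s$ be a flattening of $S$ near one of its points, and put $\rho=(0,\dots,0,|\nu|)$. The maps $g|_W$ and $\rho$ have the same zero set and take values in complementary subspaces. Let $H$ be the homeomorphism given by Proposition \ref{transport} for this pair. Then
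\begin{equation}
\label{chart}
(x,z)\mapsto\bigl(H_z(x),\,\nu(z),\,t(z)\bigr)
\end{equation}
is an open embedding of $E\times W$ in $E\times\C^a\times\C^s$. In these coordinates $\widehat S$ is the set $x=0$, $\nu=0$, and $f_g$ becomes
\[
F\bigl(x,(0,\dots,0,|\nu|)\bigr),
\]
which does not involve $t$. This proves topological triviality.

Since $S$ is connected, all points of $\widehat S$ have the same topological type. By Theorem \ref{complement} no other point of $X$ has that type.
\end{proof}

\begin{theorem}
\label{main}
Suppose that $(S,0)$ is a reduced complex analytic germ. Then the following are equivalent.
\begin{enumerate}
\item $(S,0)$ is isomorphic to the germ, at one of its points, of a topological stratum of a hypersurface.
\item Some representative of $(S,0)$ is a topological manifold.
\item There is a reduced holomorphic function $f$ on an open subset of some $\C^n$, with $V(f)$ normal, such that a representative of $(S,0)$ is isomorphic to a topological stratum of $V(f)$ along which $f$ is topologically trivial.
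\end{enumerate}
If $S$ is algebraic, then $f$ in (iii) can be taken to be a polynomial.
\end{theorem}
\begin{proof}
(iii)$\implies$(i): This is immediate.

(i)$\implies$(ii): This is Proposition \ref{necessary}.

(ii)$\implies$(iii): Let $s=\dim_\C S$. Choose an open set $U\subseteq\C^m$ and a representative $S=V(g_1,\dots,g_k)\subseteq U$ that is homeomorphic to $\C^s$. Put $Z=U\times\C^s$ and $r=k+s+1$, and define
\[
g(z,\zeta)=\bigl(g_1(z),\dots,g_k(z),\zeta_1,\dots,\zeta_s,0\bigr).
\]
Its zero set is $S\times\{0\}$, which is locally flat by Lemma \ref{klee}. By Proposition \ref{flat} and Corollary \ref{away}, the function $f=f_g$ has the required properties. It is a polynomial if the $g_i$ are.
\end{proof}

\begin{examples}
\label{examples}
The following are topological strata of hypersurfaces.
\begin{enumerate}
\item Any irreducible curve germ, since its normalization is a homeomorphism.
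\item The normal threefold $z_1^2+z_2^2+z_3^2+z_4^3=0$, which is a topological manifold by \cite{brieskorn}.
\item For any germ $Y=V(g_1,\dots,g_k)\subseteq(\C^m,0)$, the image of
\[
(z,b)\mapsto\bigl(z,b^2,b^3,b\,g_1(z),\dots,b\,g_k(z)\bigr).
\]
This map is finite and injective, and is an immersion exactly off $Y\times\{0\}$. So the singular locus of a topological stratum can be any prescribed germ $Y$.
\end{enumerate}
\end{examples}

\begin{remark}
The construction does not depend on the choice among the usual notions of topological type. Along $\widehat S$ the germs of $f_g$ are topologically right equivalent, which is the strongest notion. On the other hand, Alexander duality computes the cohomology of the local complement from the local homology of $X$. So $\widehat S$ is distinguished from the other points even by homeomorphisms of $X$ that do not extend to the ambient space.
\end{remark}

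\section{Applications}
\label{sec:appl}

\subsection*{A cuspidal stratum}
Take $r=3$ and the cusp $S\subset\C^3$ of Example \ref{cusp}. On $E\times\C^3=\C^{14}$ put
\[
P=\sum_{j=0}^3(v_0y_j+v_1y_{j+1})\,w_j .
\]

\begin{corollary}
\label{explicit}
The polynomials
\[
f=P+v_0w_1(z_1^2-z_2^3)+v_0w_2z_3
\qquad\mbox{and}\qquad
f'=P+v_0w_1z_1+v_0w_2z_2
\]
have the following properties.
\begin{enumerate}
\item There is a homeomorphism $\Psi$ of $\C^{14}$ fixing the origin with $f'\circ\Psi=f$.
\item The topological stratum of $V(f)$ through the origin is the cusp $\widehat S$.
\item There is no non-singular curve in $V(f)$ through the origin along which the Betti numbers of the Milnor fibre of $f$ are constant.
\end{enumerate}
\end{corollary}
\begin{proof}
We have $f=f_g$ and $f'=f_{g'}$ for $g=(z_1^2-z_2^3,z_3,0)$ and $g'=(z_1,z_2,0)$. Part (i) is Theorem \ref{invariance}, applied to the homeomorphism of Example \ref{cusp}, which fixes the origin. Part (ii) is Proposition \ref{flat}. By Corollary \ref{milnor}, a curve as in (iii) would lie in $\widehat S$, and so would equal it near the origin.
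\end{proof}

Note that $f'$ does not involve $z_3$. Thus a germ can be topologically equivalent to an analytically trivial family and yet be equisingular along no non-singular curve.

\subsection*{Smoothing a stratum in a trivial family}
The change from a singular stratum to a non-singular one can take place in a deformation.

\begin{corollary}
There is a polynomial family $f_t$, $t\in\C$, that is topologically right trivial by homeomorphisms fixing the origin, and such that the topological stratum of $V(f_t)$ through the origin is a cusp for $t=0$ and a non-singular curve for $t\neq0$.
\end{corollary}
\begin{proof}
Let $S_t=\{(s^3,s^2,ts):s\in\C\}\subset\C^3$. This is the cusp for $t=0$ and a twisted cubic otherwise. The union of the sets $S_t\times\{t\}$ is the image of a finite polynomial map. So it is the zero set of a polynomial map $G(z,t)$, and we may take the last component of $G$ to be zero. Put $f_t=f_{G(\cdot,t)}$.

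Let $\Phi:\C^2\to\C$ be continuous with $\Phi(s^3,s^2)=s$. The homeomorphism
\[
(z,t)\mapsto\bigl(z_1,\,z_2,\,z_3+t\,\Phi(z_1,z_2),\,t\bigr)
\]
carries $S_0\times\C$ onto $V(G)$. Apply Theorem \ref{invariance} on $\C^3\times\C$ to the maps $G(z,0)$ and $G(z,t)$. This gives a trivialization that preserves $t$, fixes the origin and carries $\widehat S_0$ to $\widehat S_t$. By Proposition \ref{flat}, $\widehat S_0$ is a topological stratum, and hence so is each $\widehat S_t$.
\end{proof}

\subsection*{Coarsest stratifications}
One might hope to repair the topological strata by subdividing them into manifolds in a least wasteful way. This too is impossible.

\begin{definition}
A {\em topologically trivial stratification} of $X\subset M$ is a locally finite partition of $X$ into connected complex submanifolds, with analytic closures and boundaries, that has the following property. Each point $q$ of a stratum $Y$ has a neighbourhood in $M$ homeomorphic to $N\times U$, where $U$ is a connected neighbourhood of $q$ in $Y$, in such a way that $Y$ corresponds to $\{{\rm point}\}\times U$ and every stratum corresponds to the product of a subset of $N$ with $U$.
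\end{definition}
Whitney stratifications have this property, and among them there is one that all the others refine, see Chapter VI of \cite{teissier}.

\begin{theorem}
\label{coarsest}
There is a normal affine algebraic hypersurface with two topologically trivial stratifications that are not refinements of any common topologically trivial stratification. In particular, it has no coarsest one.
\end{theorem}
\begin{proof}
Let $S$ be the image of
\[
\C^2\to\C^4\times\C^2,\qquad (a,b)\mapsto(a,b^2,b^3,ab,0,0).
\]
As in Examples \ref{examples}(iii), it is homeomorphic to $\C^2$ and its only singular point is the origin. It contains the line $L$ given by $b=0$. By Lemma \ref{klee} there is a global flattening $(\nu,t)$ of $S$ in $\C^6$ with $t=(a,b)$ on $S$. Choose a polynomial map $g$ with zero set $S$ and last component zero. Let $X=V(f_g)$ and $\widehat L=\{0\}\times L$.

Divide $X\setminus\widehat S$ into the set of regular points of $f_g$ and the sets of critical points at which the Hessian has a given rank, and take connected components. By Lemma \ref{normalforms} these pieces are complex manifolds, and the partition is holomorphically a product along each of them. We complete it in two ways:
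\[
{\cal S}\ \mbox{ by adding }\ \widehat S\setminus\{0\}\mbox{ and }\{0\},
\qquad
{\cal S}'\ \mbox{ by adding }\ \widehat S\setminus\widehat L\mbox{ and }\widehat L .
\]

We check triviality at points of $\widehat S$ using the coordinates (\ref{chart}), which here are global. By Lemma \ref{normalforms}, whether a point $(x,z)\in X\setminus\widehat S$ is critical, and the rank of the Hessian if it is, can be read from $F$ at $(x,g(z))$. By the last assertion of Proposition \ref{transport}, they can equally be read from $F$ at $(H_z(x),\rho(z))$. In the new coordinates they are therefore independent of $t$. So each stratum outside $\widehat S$ is a product with the $(a,b)$-plane. The set $\widehat S$ is that plane, and $\widehat L$ is its $a$-axis. Hence both $\cal S$ and ${\cal S}'$ are topologically trivial.

Suppose that both refine a topologically trivial stratification, and let $Y$ be its stratum through the origin. Then $Y$ contains $\widehat L$. So it meets $\widehat S\setminus\{0\}$, and therefore contains $\widehat S$. The topological type is constant on $Y$, so $Y\subseteq\widehat S$ by Theorem \ref{complement}. Thus $Y=\widehat S$, which is not a complex manifold.
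\end{proof}

\section{Final remarks}
\begin{remark}
In the terminology of \cite{masseyduke} the strata constructed here are not {\em visible}. Indeed, their complex links \cite{gm} are contractible. To see this, replace $Z$ by a normal slice to $S$, of dimension $e\geq1$, at a general point $z_0$. The derivatives of $f_g$ in the variables $(y,z)$ are
\[
\Bigl(c(v,w),\ v_0\sum_j w_j\,dg_j(z)\Bigr).
\]
As $z\to z_0$, their limiting directions lie in an image of $\P^1\times\P^r$, which is a proper closed subset of $\P^{r+1+e}$. So the general polar curve is empty. The complex link of a hypersurface is a wedge of spheres whose number is the multiplicity of this curve, see \cite{masseyduke}.

We do not know whether a topological stratum with non-contractible complex link must be non-singular. A component of the critical locus has non-contractible complex link at a general point, so this question includes the situation of Conjecture B of \cite{bob1dim}.
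\end{remark}

\begin{remark}
Sampaio \cite{sampaio} proved that an analytic germ which is bi-Lipschitz homeomorphic to a ball is non-singular. Any equivalence between the two germs in Corollary \ref{explicit} carries the cusp to a line, so none is bi-Lipschitz. Singular strata are thus a feature of topological equisingularity that Lipschitz equisingularity does not share.
\end{remark}

\begin{remark}
We have not tried to minimize the number of variables. It would be useful to know the least dimension of a hypersurface, and of its critical locus, for which a singular topological stratum exists.
\end{remark}

\end{document}
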